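\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\let\eps\varepsilon
\newcommand{\reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Optimal Size and Weight for Spanners Built Without Coordination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gao and Zhou showed that a sparse $(1+\eps)$-spanner can be built by $n$ agents in $\reals^d$ who check candidate edges in an arbitrary order. Their setting contains the online spanner problem. There, the best known weight is $O(\eps^{-d}\log n)$ times that of the minimum spanning tree. We give a rule that, for every order of the checks, builds $O(\eps^{1-d}n)$ edges and achieves the ratio
$O(\eps^{-d}+\eps^{-1}\log n/\log(1/\eps))$
in every fixed dimension $d\ge3$. Both bounds are optimal. In the plane we obtain the same result with $\eps^{-2}\log(1/\eps)$ as the first term, and we prove that this extra logarithm cannot be removed. The analysis charges edges to the flatness numbers of the analyst's traveling salesman theorem.
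\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in $\reals^d$. A graph on $P$, with edges weighted by Euclidean length, is a \emph{$(1+\eps)$-spanner} if every two points $p,q$ are joined by a path of length at most $(1+\eps)|pq|$. Its \emph{lightness} is its total weight divided by the weight $L$ of a minimum spanning tree of $P$.

Gao and Zhou~\cite{GZ} asked how good a spanner can be when nobody plans it. Each point is an agent, pairs of agents are checked in an arbitrary order, and an edge can be built only when its pair is checked. Their rule builds an edge unless some existing edge has nearly the same endpoints. It produces $O(\eps^{-d}n)$ edges, lightness $O(\eps^{-d-1}\log\alpha)$ and maximum degree $O(\eps^{-d}\log\alpha)$, where $\alpha$ is the aspect ratio of $P$.

We ask what the best rule can achieve. A decision may depend on the earlier checks and on the positions of the agents that have appeared so far. It may not depend on future agents or on $n$. Whenever all pairs among the agents seen so far have been checked, the graph must be a spanner on them. One admissible order introduces the points one by one and checks each against all its predecessors. Hence every rule is also an algorithm for the \emph{online} spanner problem~\cite{BT}, in which points arrive one at a time and edges cannot be deleted.

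\paragraph{Our contribution.}
Throughout, $d\ge2$ is fixed, hidden constants depend only on $d$, and
\[K=\frac{\log n}{\log(1/\eps)}.\]

\begin{theorem}\label{thm:main}
For $0<\eps<1/2$ there is a deterministic rule that, for every order of the checks, builds a $(1+\eps)$-spanner with the following properties.
\begin{itemize}
\item It has $O(\eps^{1-d}n)$ edges and maximum degree $O(\eps^{-d}\log 2\alpha)$.
\item For $d\ge3$, its lightness is $O(\eps^{-d}+\eps^{-1}K)$.
\item For $d=2$, its lightness is $O(\eps^{-2}\log(1/\eps)+\eps^{-1}K)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\eps$ be sufficiently small and $n\ge\eps^{-d-1}$. In the worst case, every online $(1+\eps)$-spanner on $n$ points has $\Omega(\eps^{1-d}n)$ edges and lightness $\Omega(\eps^{-d}+\eps^{-1}K)$. For $d=2$, its worst-case lightness is
$\Omega(\eps^{-2}\log\min\{K,1/\eps\}+\eps^{-1}K)$.
\end{theorem}

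The first assertion of Theorem~\ref{thm:lower} combines known bounds~\cite{LS,BT}. The planar assertion is new. Together, the two theorems determine the optimal lightness up to a constant factor for all $d\ge3$. In the plane they determine it when $\log n\ge\eps^{-c}$, for any fixed $c>0$. For smaller planar instances a gap of at most $O(\log(1/\eps))$ remains.

Our rule uses more information than that of~\cite{GZ}: an agent consults the seniority, the ranks and the planned edges of nearby agents. We make no claim about hop counts or doubling metrics.

\paragraph{Related work.}
Smid~\cite{Smid} proved lightness $O(\log n)$ under the weak gap property, a separation condition similar to the rule of~\cite{GZ}. Bhore and T\'oth~\cite{BT} showed that the optimal online lightness on a line is $\Theta(\eps^{-1}K)$. The best previous result in $\reals^d$ is due to Bhore, Filtser, Khodabandeh and T\'oth~\cite{BFKT}. They obtain $O(\eps^{1-d}\log(1/\eps)\,n)$ edges and lightness $O(\eps^{-d}\log n)$. Theorem~\ref{thm:main} removes the logarithm from the size, and replaces the product in the lightness by an optimal sum. They also prove a planar ratio of $O(\eps^{-3/2}\log(1/\eps)\log n)$ against the lightest spanner, which is a different benchmark. Dynamic spanners can have lightness independent of $n$~\cite{BCF}, but they delete edges.

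Offline, Le and Solomon~\cite{LS} proved that the optimal lightness lies between $\Omega(\eps^{-d})$ and $O(\eps^{-d}\log(1/\eps))$. For $d\ge3$ and $K=O(\eps^{1-d})$, Theorem~\ref{thm:main} closes this gap too.

Our rule modifies the ordered greedy algorithm of~\cite{BT,BFKT} by letting the permitted stretch depend on the endpoints. Representing a quadtree cell by its first point is taken from~\cite{BFKT}. The weight analysis uses the theorem of Jones~\cite{Jones} and Okikiolu~\cite{Oki}, and the bisection in Lemma~\ref{lem:degree} imitates Jones's construction. Section~\ref{sec:heavy} adapts three standard devices from analysis: stopping-time decompositions~\cite{DS}, a mean-zero $L^2$ estimate in the spirit of the high--low method~\cite{GSW}, and the Rademacher--Menshov argument.

\paragraph{Organization.}
Section~\ref{sec:rule} gives the rule and Section~\ref{sec:size} bounds its size. Section~\ref{sec:weight} bounds the weight, except for one class of edges in dimension $d\ge3$, which is treated in Section~\ref{sec:heavy}. Section~\ref{sec:lower} proves the lower bounds.

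\section{Uncoordinated construction with graded stretch}\label{sec:rule}

We write $a\lesssim b$ for $a=O(b)$. We assume that $\eps$ is a power of two, sufficiently small in terms of $d$, and prove stretch $1+3\eps$. Rescaling $\eps$ then gives Theorem~\ref{thm:main}. Fix powers of two $A$ and $W$ with
\[48d\le A<96d,\qquad \eps^{-1/50}\le W<2\eps^{-1/50}.\]

Order the agents by their first appearance in a check, breaking ties arbitrarily. This defines \emph{older} and \emph{younger}. Dyadic cubes are half-open, $s(Q)$ is the side of $Q$, and $cQ$ is its concentric dilate. A \emph{$\delta$-cube} is a dyadic cube of side $\delta$. A cube is \emph{nonempty} if it meets $P$, and its oldest point is its \emph{founder}. The \emph{rank} $\rho(p)\in(0,\infty]$ is the supremum of the sides of the cubes founded by $p$. It is known as soon as $p$ appears. A $\delta$-cube contains at most one point of rank at least $\delta$.

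Define
\[
\psi(\rho,\ell)=\frac{(\eps\ell)^2}{\eps\ell+A\rho},\qquad
T(p,q)=(1+\eps)|pq|+\psi(\rho(p),|pq|)+\psi(\rho(q),|pq|).
\]
We have $0\le\psi\le\eps\ell$ and $0\le\partial\psi/\partial\ell\le\eps$. Moreover, $\psi$ is nonincreasing in $\rho$, and $\psi/\ell$ is nondecreasing in $\ell$.

\paragraph{The rule.}
\emph{When $p$ first appears, it considers the older agents $q$ in order of increasing distance. It plans the edge $pq$ if the edges planned so far contain no path from $p$ to $q$ of length at most $T(p,q)$. When a pair is checked, its edge is built if and only if it has been planned.}

\medskip
The decision to plan $pq$ involves only agents within distance $2|pq|$ of $p$. Once all pairs among the agents seen so far have been checked, the built graph equals the planned graph. It is a $(1+3\eps)$-spanner because $T(p,q)\le(1+3\eps)|pq|$. From now on, the first letter in an edge $pq$ denotes its younger endpoint. The rule implies that, for every edge $pq$ and every $z$ older than $p$ with $|pz|<|pq|$,
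\begin{equation}\label{eq:relay}
T(p,z)+T(z,q)>T(p,q).
\end{equation}

\begin{lemma}\label{lem:rank}
Every edge $pq$ satisfies $\rho(p)>\eps|pq|/A$.
\end{lemma}
\begin{proof}
Put $\rho=\rho(p)$ and $\ell=|pq|$, and suppose $A\rho\le\eps\ell$. The founder $z$ of the $2\rho$-cube containing $p$ is older than $p$. It has rank at least $2\rho$, and $|pz|\le2\sqrt d\rho<\ell$. Since $\psi(\rho,\ell)-\psi(2\rho,\ell)\ge A\rho/6$,
\[T(p,z)+T(z,q)\le T(p,q)+4|pz|-A\rho/6\le T(p,q).\]
This contradicts \eqref{eq:relay}.
\end{proof}

A \emph{scale} is a power of two $\delta$. We always write $r=2A\delta/\eps$. An edge $pq$ has scale $\delta$ if $r/2\le|pq|<r$, and then $\rho(p)>\delta$. The \emph{star} $Y(p,\delta)$ is the set of older endpoints of the edges of scale $\delta$ planned by $p$.

\begin{lemma}[Blocking]\label{lem:block}
Let $pq$ be an edge of scale $\delta$ and length $\ell$. Let $z$ be older than $p$, with $t=|pz|\le0.8\ell$ and $\theta=\angle zpq\le1$. Then
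\[
t\theta^2+\frac{\delta^2}{\rho(z)}\ \gtrsim\ \frac{\delta^2}{\rho(p)}+\frac t\ell\cdot\frac{\delta^2}{\delta+\rho(q)}.
\]
\end{lemma}
\begin{proof}
The law of cosines gives $|zq|\le\ell-t/10$ and $t+|zq|-\ell\le3t\theta^2$. By \eqref{eq:relay} and the monotonicity of $\psi/\ell$,
\[
(1+\eps)(t+|zq|-\ell)+2\psi(\rho(z),\ell)>
\Bigl(1-\frac t\ell\Bigr)\psi(\rho(p),\ell)+\Bigl(1-\frac{|zq|}\ell\Bigr)\psi(\rho(q),\ell).
\]
Now use $\psi(\rho,\ell)\asymp\delta^2/(\delta+\rho)$ and $\rho(p)>\delta$.
\end{proof}

Split every star into $O(1)$ \emph{groups} of diameter at most $r/12$.

\begin{lemma}[Stars]\label{lem:star}
Distinct points $q,q'$ in one group of $Y(p,\delta)$ satisfy
\begin{equation}\label{eq:anti}
|qq'|\ge\bigl||pq|-|pq'|\bigr|+A\delta/2.
\end{equation}
Consequently:
\begin{enumerate}
\item[(a)] $O(1)$ edges of the star lie within angle $\eps$ of any direction, and $|Y(p,\delta)|\lesssim\eps^{1-d}$.
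\item[(b)] A ball of radius $w\ge\delta$ contains $O((w/\delta)^{d-1})$ points of the star.
\item[(c)] $O((\eps\sqrt W)^{1-d})$ points of the star have rank at least $W\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $pq'$ was planned first, so $|pq'|\le|pq|$. Then $|pq'|+T(q',q)>T(p,q)$, and hence
$|pq'|+(1+3\eps)|qq'|>(1+\eps)|pq|$.
Since $|qq'|\le|pq|/6$, this gives \eqref{eq:anti}. The law of cosines now yields
\[r^2(\angle qpq')^2\ge|qq'|^2-(|pq|-|pq'|)^2\ge A\delta|qq'|/2.\]
So the directions in a group are $\Omega(\eps)$-separated, and packing on the sphere gives (a) and (b). The points in (c) lie in distinct $W\delta$-cubes, so they split into $2^d$ sets that are $W\delta$-separated. Within one such set and one group, the directions are $\Omega(\eps\sqrt W)$-separated.
\end{proof}

\section{The spanner has optimal size}\label{sec:size}

An edge $pq$ of length $\ell$ is \emph{$\varphi$-clear} if no point $z$ older than $p$ satisfies both
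\[\ell/W^3\le|pz|\le3\ell/4\quad\text{and}\quad\angle zpq\le\varphi.\]

\begin{lemma}\label{lem:clear}
An edge of scale $\delta$ with an endpoint of rank less than $W\delta$ is $\eps^{2/3}$-clear.
\end{lemma}
\begin{proof}
Put $\varphi=\eps^{2/3}$. Suppose $z$ violates the definition, and let $t=|pz|$. Apply Lemma~\ref{lem:block} to the founder of the dyadic cube containing $z$ whose side lies in $(\varphi t/2,\varphi t]$. This founder is at distance $(1+O(\varphi))t$ from $p$, at angle $O(\varphi)$ from $pq$. The left side of the lemma is therefore
$O(t\varphi^2+\delta^2/(\varphi t))=O(t\eps^{4/3}W^6)$.
The right side is $\Omega(t\eps/W)$. This is impossible, since $W^7\ll\eps^{-1/3}$.
\end{proof}

Partition the scales into \emph{windows} $\delta_0\le\delta<W\delta_0$, where $\delta_0$ is an integer power of $W$. Within a window, write $r_0=2A\delta_0/\eps$ and $r_1=Wr_0$.

\begin{theorem}\label{thm:size}
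The spanner has $O(\eps^{1-d}n)$ edges and maximum degree $O(\eps^{-d}\log2\alpha)$.
\end{theorem}
\begin{proof}
We first show that a point $p$ plans $O(\eps^{1-d})$ edges in one window. By Lemma~\ref{lem:star}(c), the edges not covered by Lemma~\ref{lem:clear} number $O((\eps\sqrt W)^{1-d}\log W)=O(\eps^{1-d})$. Consider the other edges within angle $\eps$ of a given direction. They are $\eps^{2/3}$-clear, so their lengths differ by a factor of at most $4/3$. By Lemma~\ref{lem:star}(a), there are $O(1)$ of them. This proves the claim.

Next we count the pairs consisting of a window and a point that plans an edge in it. Take nested sets $N(s)\supseteq N(2s)$, where $N(s)$ is a maximal $s$-separated subset of $P$. If $p$ plans an edge in the window of $\delta_0$, map it to a point of $N(\delta_0)$ within distance $\delta_0$. This map is $O(1)$-to-one because $\rho(p)>\delta_0$. Every image has a neighbor in $N(\delta_0)$ within distance $2r_1$. The images lying in $N(8r_1)$ have distinct such neighbors, all outside $N(8r_1)$. So there are at most $2|N(\delta_0)\setminus N(8r_1)|$ images. Since $8r_1/\delta_0=W^{O(1)}$, each point lies in $O(1)$ of these differences. Hence there are $O(n)$ pairs, and the size bound follows.

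At scale $\delta$, the younger neighbors of a point lie in distinct $\delta$-cubes within distance $r$, so there are $O(\eps^{-d})$ of them. Only $O(\log2\alpha)$ scales occur.
\end{proof}

\section{Weight of the spanner}\label{sec:weight}

\subsection{Flatness numbers}

For a set $E$ and a dyadic cube $Q$, let $\beta_E(Q)s(Q)$ be the smallest radius of a cylinder, around a line, that contains $E\cap3Q$. We use both halves of the analyst's traveling salesman theorem~\cite{Jones,Oki}. The sums run over all dyadic cubes.
\begin{itemize}
\item A compact connected set $\Gamma\subset\reals^d$ satisfies $\sum_Q\beta_\Gamma(Q)^2s(Q)\lesssim\operatorname{length}(\Gamma)$.
\item A bounded set $E\subset\reals^d$ lies in a connected set of length $O(\diam E+\sum_Q\beta_E(Q)^2s(Q))$.
\end{itemize}
Let $\Gamma$ be the union of the segments of a minimum spanning tree of $P$. Put $\beta=\beta_\Gamma$ and $b(Q)=\beta(Q)^2s(Q)$, so that $\sum_Qb(Q)\lesssim L$. Define
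\[J(U;\delta,\sigma)=\sum\{b(Q):\ \delta\le s(Q)\le\sigma,\ 3Q\cap U\ne\emptyset\}.\]
A connected set containing $m\ge2$ points at mutual distance at least $\delta$ has length at least $m\delta/2$. In particular, there are $O(1+L/\delta)$ nonempty $\delta$-cubes.

\begin{lemma}[Counting]\label{lem:count}
Let $\delta\le\sigma$. Suppose $E\subset\Gamma$ has diameter $O(\sigma)$ and has $O(1)$ points in every ball of radius $\delta$. Then $|E|\delta\lesssim\sigma+J(E;\delta,\sigma)$.
\end{lemma}
\begin{proof}
After splitting $E$ into $O(1)$ parts, we may assume it is $4\sqrt d\,\delta$-separated. Apply the second half of the theorem. Cubes of side less than $\delta$ have $\beta_E=0$. Cubes of side greater than $\sigma$ contribute $O(\sigma)$ in total, since $O(1)$ of each size are relevant and $\beta_E(Q)\lesssim\sigma/s(Q)$. For the other cubes, use $\beta_E\le\beta$.
\end{proof}

A \emph{block} of scale $\delta$ is an $r$-cube $B$. An edge $pq$ of scale $\delta$ belongs to the block of that scale containing $p$. Put $J_B=J(7B;\delta,16r)$. Each cube contributes at $O(\log(1/\eps))$ scales, and to $O(1)$ blocks at each scale. Hence
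\begin{equation}\label{eq:J}
\sum_BJ_B\lesssim L\log(1/\eps).
\end{equation}
For $p\in B\cap P$, let $Z(p)$ be the part of $\Gamma$ within distance $3r$ of $p$. The $4r$-cube containing $p$ contributes to $J_B$, so
\begin{equation}\label{eq:tube}
Z(p)\text{ lies within distance }O(\sqrt{rJ_B})\text{ of a line through }p.
\end{equation}

\subsection{Flatness controls stars and angles}

\begin{lemma}\label{lem:degree}
If $p$ lies in a block $B$ of scale $\delta$, then $|Y(p,\delta)|\lesssim1+J_B/\delta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:count}, we may assume that $J_B/r$ is less than a small constant. Take the line in \eqref{eq:tube} as the $x$-axis, with origin $p$, and put $Z=Z(p)$. Consider one group of the star. We may assume its $x$-coordinates lie in $[r/3,r]$.

Each point of the group is joined to $p$ by a path in $\Gamma$. This path stays in $Z$ until it reaches $x=r/4$ or $x=2r$. Split the group into two parts accordingly, and let $Y$ be one part. There is then an interval $I_0\subseteq[r/4,2r]$, of length at least $r/12$, that contains the $x$-coordinates of $Y$ and is covered by the $x$-coordinates of $Z$. For each $x\in I_0$, choose a point $g(x)\in Z$ with that coordinate.

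For an interval $I=[x,x']$, let $Z_I$ be the part of $Z$ over $I$, and let $c_I$ be the segment $g(x)g(x')$. Let $Q_I$ be the dyadic cube containing $g(x)$ with side in $[6|I|,12|I|)$. Fix a small constant $\beta_*>0$. Starting from $I_0$, we bisect intervals while maintaining $\diam Z_I\le6|I|$, which implies $Z_I\subset3Q_I$.
\begin{itemize}
\item If $|I|\le\delta/6$, stop and call $I$ \emph{short}.
\item Otherwise, if $|c_I|>2|I|$ or $\beta(Q_I)>\beta_*$, stop and call $I$ \emph{bad}.
\item Otherwise, bisect $I$.
\end{itemize}
In the last case $Z_I$ lies within $O(\beta(Q_I)|I|)$ of $c_I$. Hence $\diam Z_I\le3|I|$, and both halves satisfy the invariant. By Pythagoras, replacing $c_I$ by the two new segments adds length $O(b(Q_I))$.

Each dyadic cube serves as $Q_I$ for $O(1)$ intervals. Also $|c_{I_0}|\le|I_0|+O(J_B)$ by \eqref{eq:tube}. So the final segments form a polygonal path $\Pi$ of length $|I_0|+O(J_B)$. A bad interval satisfies $|I|<|c_I|-|I|$ or $|I|\lesssim b(Q_I)$. Thus the bad intervals have total length $O(J_B)$.

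By Lemma~\ref{lem:count}, $O((|I|+J(Z_I;\delta,6|I|))/\delta)$ points of $Y$ lie over a bad interval $I$. A cube $Q$ contributes to $O(1)$ of these sums, because the intervals concerned have disjoint interiors, have length $\Omega(s(Q))$, and meet the projection of $3Q$. So $O(J_B/\delta)$ points of $Y$ lie over bad intervals.

Each of the remaining $m$ points lies within $\delta$ of a vertex of $\Pi$. List them in the order of these vertices and apply \eqref{eq:anti} to consecutive points. With $I_0=[x_0,x_1]$, we obtain
\[
\operatorname{length}(\Pi)\ge|p\,g(x_1)|-|p\,g(x_0)|+(m-1)A\delta/2-2m\delta.
\]
By \eqref{eq:tube} and $x_0\ge r/4$, the first difference is at least $|I_0|-O(J_B)$. Hence $m\lesssim1+J_B/\delta$.
\end{proof}

\begin{lemma}\label{lem:angle}
Let $pq$ be an edge in a block $B$. If $z\in P$ satisfies $\delta\le t=|pz|<r$ and $\theta=\angle zpq\le\pi/2$, then $t\theta^2\lesssim J_B$.
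\end{lemma}
\begin{proof}
For each power of two $\lambda\in[t,r]$, let $Q_\lambda$ be the $\lambda$-cube containing $p$. The points of $\Gamma$ within distance $\lambda$ of $p$ lie within $2\beta(Q_\lambda)\lambda$ of a line through $p$. By connectedness, $\Gamma$ has a point at distance exactly $\lambda/2$ from $p$. So the lines for $\lambda$ and $\lambda/2$ make an angle $O(\beta(Q_\lambda)+\beta(Q_{\lambda/2}))$. Compare $pz$ with the first line and $pq$ with the last. This gives $\theta\lesssim\sum_\lambda\beta(Q_\lambda)$. By Cauchy--Schwarz,
$\theta^2\lesssim\sum_\lambda b(Q_\lambda)\sum_\lambda\lambda^{-1}\lesssim J_B/t$.
\end{proof}

\subsection{Horizons}

The next lemma prevents one region from paying for many scales. Fix a window and an angle $\varphi\le1/2$. For $z\in P$ and a unit vector $u$, put
\[V(z,u)=\{y:\ |zy|\ge r_0/10,\ \angle(y-z,u)\le\varphi/2\}.\]
The \emph{horizon} $h(z,u)$ is the distance from $z$ to the nearest point of $V(z,u)$ that is older than $z$. It is infinite if there is no such point.

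Consider a $\varphi$-clear edge $pq$ of the window, within angle $\varphi/10$ of $u$. Suppose it is assigned an \emph{anchor}, that is, a point $z\in P$ not younger than $p$ with $|pz|\le\varphi r_0/100$. Call the edge \emph{screened} if $h(z,u)\le2r$, and \emph{open} otherwise.

\begin{lemma}\label{lem:horizon}
(a) For given $z$ and $u$, the screened edges have at most four different scales.

(b) Let $z'$ be the anchor of an open edge, and let $pq$ be an edge of the same scale. If $q\in V(z',u)$ and $|z'q|\le2r$, then $z'$ is older than $p$.
\end{lemma}
\begin{proof}
A point of $V(z,u)$ that is older than $z$ and within $r/4$ of $z$ would violate the $\varphi$-clearness of the edge. Thus a screened edge has $r/4\le h(z,u)\le2r$, which proves (a). In (b), openness forces $q$ to be younger than $z'$, and $p$ is younger than $q$.
\end{proof}

\subsection{Summing over the blocks}

Call a block \emph{flat} if $J_B<\delta$.

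\begin{lemma}\label{lem:flat}
The edges in flat blocks have total weight $O((\eps^{-2}\log(1/\eps)+\eps^{-1}K)L)$.
\end{lemma}
\begin{proof}
Edges shorter than $L/n^2$ weigh at most $L$ in total, and no edge is longer than $L$. This leaves $O(\log n)$ scales, all with $r\le2L$, in $O(1+K)$ windows. By Lemma~\ref{lem:degree}, each star in a flat block has $O(1)$ edges. Let $C_1$ be a large constant. We distinguish three kinds of edges $pq$.

\emph{(i) $\rho(p)\ge W\delta$.} There are $O(1+L/(W\delta))$ such points at each scale. Their edges weigh $O(L+L\log n/(\eps W))=O(L+\eps^{-1}KL)$ over all scales.

\emph{(ii) $\rho(p)<W\delta$ and $\delta^2/\rho(p)\le C_1J_B$.} These points have rank at least $\max\{\delta,\delta^2/(C_1J_B)\}$. By Lemma~\ref{lem:count}, $B$ contains $O(rJ_B/\delta^2)$ of them. Their edges weigh $O(\eps^{-2}J_B)$, and we sum using \eqref{eq:J}.

\emph{(iii) $\delta^2/\rho(p)>\max\{\delta/W,C_1J_B\}$.} These edges are $\frac12$-clear. Indeed, suppose $z$ violates the definition, and apply Lemma~\ref{lem:block} to the founder of the $W^2\delta$-cube containing $z$. Together with Lemma~\ref{lem:angle}, it gives $\delta^2/\rho(p)\lesssim J_B+\delta/W^2$. This is false for large $C_1$.

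It remains to bound the edges of kind (iii). Fix a window, and put $\varphi=1/2$ and $\lambda=r_0/W$. Assign each edge to one of $O(1)$ directions $u$, within angle $1/20$ of it. Anchor $pq$ at the founder of the $\lambda$-cube containing $p$. By Lemma~\ref{lem:count}, a $\lambda$-cube in a flat block contains $O(\lambda/\delta)$ points of rank greater than $\delta$. So its edges weigh $O(\lambda/\eps)$ at each scale. There are $O(L/\lambda)$ nonempty $\lambda$-cubes. By Lemma~\ref{lem:horizon}(a), the screened edges of the window weigh $O(L/\eps)$.

Divide each block into $O(1)$ parts of diameter at most $r/100$. Let $p_1q_1$ and $p_2q_2$ be open edges with the same scale and the same $u$, with $p_1,p_2$ in the same part. By Lemma~\ref{lem:horizon}(b), each anchor is older than the younger endpoint of the other edge. We claim that $|p_1p_2|=O(\lambda)$.

Suppose $|p_1p_2|$ exceeds a large constant times $\lambda$. By \eqref{eq:tube}, all four endpoints lie within $O(\sqrt{r\delta})\ll\lambda$ of a line. After exchanging the indices if necessary, $\angle p_2p_1q_1\le1/10$. The anchor of $p_2q_2$ then violates the $\frac12$-clearness of $p_1q_1$. This proves the claim.

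So the open edges of a block start in $O(1)$ of its $\lambda$-cubes, and they weigh $O(\lambda/\eps)=O(r/(\eps W))$. There are $O(L/r)$ nonempty blocks at each scale, and $\log W$ scales in the window. Hence the open edges of the window also weigh $O(L/\eps)$. Summing over the $O(1+K)$ windows completes the proof.
\end{proof}

Call a star \emph{heavy} if it has at least $\eps^{1-d}/W$ edges.

\begin{theorem}\label{thm:weight}
For $d=2$, the spanner has weight $O((\eps^{-2}\log(1/\eps)+\eps^{-1}K)L)$. For $d\ge3$, the edges outside heavy stars have weight $O((\eps^{-d}+\eps^{-1}K)L)$.
\end{theorem}
\begin{proof}
Flat blocks are covered by Lemma~\ref{lem:flat}. By Lemma~\ref{lem:count}, a block contains $O((r+J_B)/\delta)$ nonempty stars. If $\delta\le J_B<r$, Lemma~\ref{lem:degree} bounds its weight by $O(\eps^{-2}J_B)$. If $J_B\ge r$, its stars with at most $D$ edges weigh $O(D\eps^{-1}J_B)$. Take $D=O(1/\eps)$ for $d=2$ and $D=\eps^{1-d}/W$ for $d\ge3$, and apply \eqref{eq:J}.
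\end{proof}

\section{Heavy stars in dimension three and higher}\label{sec:heavy}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:size} and~\ref{thm:weight} and the next statement.

\begin{theorem}\label{thm:heavy}
For $d\ge3$, the heavy stars have total weight $O(\eps^{-d}L)$.
\end{theorem}

Fix a window, and put $\Lambda=\sum\{b(Q):\delta_0\le s(Q)\le r_1\}$. Each cube is counted in $O(1)$ windows. It therefore suffices to bound the weight of the heavy stars of this window by $O(\eps^{-d}\Lambda)$.

\subsection{Roots}

A \emph{district} is an $r_1$-cube $G$ containing the center $p$ of a heavy star of the window. This star lies in $3G$, and its size times $\delta_0$ is at least $\eps^{-2}\delta_0/W\gg r_1$. So Lemma~\ref{lem:count} gives $r_1\lesssim J(3G;\delta_0,r_1)$.

The \emph{initial roots} are the nonempty $W\delta_0$-cubes in the sets $3G$. By Lemma~\ref{lem:count} again, their sides sum to
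$O(\sum_GJ(3G;\delta_0,r_1))=O(\Lambda)$.

Let $n_\delta(R)$ be the number of nonempty $\delta$-cubes in $R$. Lemma~\ref{lem:count} gives a constant $C_0\ge2$ with
\[n_\delta(R)\delta\le\tfrac12C_0\bigl(s(R)+J(R;\delta,s(R))\bigr).\]
Suppose a root $R$ has $n_\delta(R)\delta>C_0s(R)$ for some scale $\delta\in[\delta_0,s(R)]$. Let $\delta_R$ be the largest such scale. Declare the nonempty $\delta_R$-cubes in $R$ to be roots, the \emph{children} of $R$, and continue recursively.

For a point $y\in P$ in an initial root and a scale $\delta$ of the window, let $R(y,\delta)$ be the smallest root containing the $\delta$-cube of $y$.

\begin{lemma}\label{lem:roots}
The sides of all roots sum to $O(\Lambda)$. If $R=R(y,\delta)$, then $n_{\delta'}(R)\le C_0s(R)/\delta'$ for all scales $\delta'\in[\delta,s(R)]$.
\end{lemma}
\begin{proof}
The sides of the children of $R$ sum to at most $C_0J(R;\delta_R,s(R))$. If $Q$ contributes to this sum, then $R$ contains one of the $3^d$ dyadic cubes $Q'$ that form $3Q$, and $\delta_R\le s(Q')$. The roots containing a given $Q'$ form a chain, and only the last two can satisfy this inequality. Thus each $Q$ contributes $O(1)$ times, which proves the first claim. If the second claim failed, a child of $R$ would contain the $\delta$-cube of $y$.
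\end{proof}

For $0<f\le1$, call a block of the window \emph{$f$-rich} if it contains the center of a heavy star of its scale with at least $f\eps^{1-d}$ edges.

\begin{lemma}\label{lem:rich}
The sum $N$ of $\eps^{1-d}\delta$ over all $f$-rich blocks, at all scales $\delta$ of the window, is $O(f^{-2}\Lambda)$.
\end{lemma}
\begin{proof}
Choose one such star $Y_B$ for each $f$-rich block $B$. Let $w(R,\delta)$ be $\delta$ times the number of pairs $(B,y)$ such that $B$ has scale $\delta$, $y\in Y_B$ and $R(y,\delta)=R$. Each $\delta$-cube accounts for $O(1)$ pairs, so $w(R,\delta)\lesssim s(R)$ by Lemma~\ref{lem:roots}. Also $\sum_{R,\delta}w(R,\delta)\ge fN$. By Cauchy--Schwarz,
\[
f^2N^2\lesssim\Lambda\sum_R\frac{(\sum_\delta w(R,\delta))^2}{s(R)}
\lesssim\Lambda\sum_{\delta'}\ \sum_{R:\,w(R,\delta')>0}\ \sum_{\delta\ge\delta'}w(R,\delta).
\]
A root with $w(R,\delta')>0$ lies in $3B'$ for some $f$-rich block $B'$ of scale $\delta'$. Only $O(1)$ chosen stars of a given scale $\delta\ge\delta'$ meet $3B'$. By Lemma~\ref{lem:star}(b),
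\[
\sum_{R\subset3B'}w(R,\delta)\lesssim\delta\Bigl(\frac{\delta'}{\eps\delta}\Bigr)^{d-1}
=\eps^{1-d}\delta'\Bigl(\frac{\delta'}\delta\Bigr)^{d-2}.
\]
Since $d\ge3$, the sum over $\delta\ge\delta'$ is $O(\eps^{1-d}\delta')$. Hence $f^2N^2\lesssim\Lambda N$.
\end{proof}

\subsection{A projection estimate}

Dimension three needs one more fact: a line that passes moderately close to many points usually passes very close to one of them. Let $u$ be a uniformly random unit vector, and let $\pi_u$ be the orthogonal projection onto $u^\perp$. For a constant $C\ge1$ and $0<a\le1$, define
\[
\kappa(x)=\frac{\mathbf 1_{|x|\le C}}{\pi C^2}-\frac{\mathbf 1_{|x|\le a}}{\pi a^2},
\qquad F_S(u,x)=\sum_{z\in S}\kappa(x-\pi_uz)\quad(x\in u^\perp).
\]

\begin{lemma}\label{lem:proj}
Let $S\subset\reals^3$ be a nonempty finite ordered set with at most one point in each unit dyadic cube. Let $F_S^*$ be the maximum of $|F_{S'}|$ over the initial segments $S'$ of $S$. Then
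\[\E_u\int_{u^\perp}(F^*_S)^2\,dx\lesssim a^{-2}|S|\log^2(2|S|).\]
\end{lemma}
\begin{proof}
The planar convolution $k=\kappa*\kappa$ is radial and is supported in the disc of radius $2C$. It satisfies $\int k=0$, $\int|k|\le4$ and $|k|\lesssim a^{-2}$. We have
\[\E_u\int F_S^2=\sum_{z,z'\in S}\E_u\,k(|\pi_u(z-z')|).\]
For each $z$, there are $O(1)$ points $z'$ with $|zz'|<4C$, and each contributes $O(a^{-2})$. If $v=|zz'|\ge4C$, then $|\pi_u(z-z')|$ has density
\[\frac{t}{v^2\sqrt{1-t^2/v^2}}=\frac t{v^2}\bigl(1+O(v^{-2})\bigr)\qquad(0\le t\le2C).\]
The main term integrates to zero against $k$, so this pair contributes $O(v^{-4})$. In $\reals^3$ these terms sum to $O(1)$ for each $z$. Therefore $\E_u\int F_S^2\lesssim a^{-2}|S|$, and the same holds for every subset of $S$.

Every initial segment is a disjoint union of $O(\log2|S|)$ dyadic ranges of indices. Every point lies in $O(\log2|S|)$ such ranges. Cauchy--Schwarz now gives the claim.
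\end{proof}

\subsection{Proof of Theorem~\ref{thm:heavy}}

For a uniformly random unit vector $u$, consider the edges of heavy stars of the window that lie within angle $\eps$ of $u$. Their \emph{cost} is the expected sum of their scales. A given edge is considered with probability $\Theta(\eps^{d-1})$ and has length $\Theta(\delta/\eps)$. So we must show that the total cost is $O(\Lambda)$.

To a star $Y(p,\delta)$ attach the root $R=R(p,\delta)$, its side $\sigma=s(R)$, and the ratio $X=\sigma/\delta\in[1,W]$. For a fixed root, different scales give different powers of two $X$. By Lemma~\ref{lem:roots}, at most $C_0X$ stars of a given scale are attached to $R$. Put $\eta=1/50$, and let $X_0$ be a large constant.

\paragraph{Inexpensive stars.}
A star with $f\eps^{1-d}$ edges costs $O(f\delta)$. We discard three kinds of stars:
\begin{itemize}
\item those with $X<X_0$;
\item those with at most $X^{-\eta}\eps^{1-d}$ edges;
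\item those with $\rho(p)\ge X^\eta\delta$, of which there are $O(X^{1-\eta})$ for each root and scale, by Lemma~\ref{lem:roots}.
\end{itemize}
Each kind costs $O(X^{-\eta}s(R))$ for a given root and scale. Summing over $X$ and $R$ gives $O(\Lambda)$.

Every remaining edge $pq$ lies in an $X^{-\eta}$-rich block and has $\rho(p)<X^\eta\delta$. It is $\eps^{2/3}$-clear by Lemma~\ref{lem:clear}. Let $z$ be older than $p$, with $\rho(z)\ge\sigma$. Define its \emph{height} $t=\langle z-p,u\rangle$ and its \emph{offset} $y=|\pi_u(z-p)|$. If $y\le t\le r/50$, Lemma~\ref{lem:block} gives $y^2/t+\eps^2r+\delta/X\gtrsim\delta X^{-\eta}$. The last two terms on the left are negligible. Hence
\begin{equation}\label{eq:offset}
y\le t\le r/50\quad\Longrightarrow\quad y^2\gtrsim t\,\delta X^{-\eta}.
\end{equation}

\paragraph{Screened edges.}
Take $\varphi=\eps^{2/3}$, and anchor each edge at the founder of its root. For a given root and a given $u$, Lemma~\ref{lem:horizon}(a) leaves at most four scales. At each of them there are $O(s(R)/\delta)$ edges, by Lemma~\ref{lem:star}(a). The screened edges therefore cost $O(\Lambda)$.

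\paragraph{Stacks of open edges.}
Fix $u$, $X$, $\delta$ and a block. Divide the block into $O(1)$ parts of diameter at most $r/100$. Cut these parts by prisms parallel to $u$ whose cross-sections are $(d-1)$-dimensional cubes of side $\sigma$. A \emph{stack} consists of the open edges with these parameters whose younger endpoints lie in one resulting piece. The block has $O((\eps X)^{1-d})$ stacks.

Let $pq$ and $p'q'$ be in one stack, and let $z'$ be the anchor of $p'q'$. The vector $q-z'$ has length between $r/3$ and $2r$, and it makes an angle $O(\eps W)\ll\varphi$ with $u$. By Lemma~\ref{lem:horizon}(b), $z'$ is older than $p$. Its offset from $p$ is $O(\sigma)$, so \eqref{eq:offset} bounds its height by $O(X^{1+\eta}\sigma)$. Thus the younger endpoints of a stack lie in $O(X^{1+\eta})$ roots of side $\sigma$, and
\begin{equation}\label{eq:stack}
\text{a stack has }O(X^{2+\eta})\text{ edges}.
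\end{equation}

Order each stack by decreasing $\langle p,u\rangle$. Call its first $\lceil X^{d-1-4\eta}\rceil$ edges \emph{front} edges, and the others \emph{buried}. A block has $O(\eps^{1-d}X^{-4\eta})$ front edges. By Lemma~\ref{lem:rich} with $f=X^{-\eta}$, the front edges with ratio $X$ cost $O(X^{-2\eta}\Lambda)$. The sum over $X$ is $O(\Lambda)$. For $d\ge4$ there are no buried edges, by \eqref{eq:stack}, and the proof is complete.

\paragraph{Buried edges in dimension three.}
Fix $X$ and $\delta$, and rescale so that $\sigma=1$ and $\delta=1/X$. A \emph{tile} is a dyadic cube of side $D$, where $X^{1-5\eta}\le D<2X^{1-5\eta}$. For a tile $U$, let $S_U$ be the set of founders of the roots of side $1$ in $U$, ordered by age.

Let $pq$ be a buried edge in a block $B$. The edges preceding it in its stack have $\Omega(X^{1-4\eta})$ distinct anchors, all older than $p$. These anchors have offset at most a constant $C_2$, and their heights lie between $-O(1)$ and $O(X^{1+\eta})$. Only $O(D)$ of them have height at most $10D$. The others lie in $O(X^{6\eta})$ tiles. So some tile $U\subset3B$ contains $\Omega(X^{1-10\eta})$ of them, and all points of $U$ have height between $D$ and $r/50$.

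Let $S'$ be the initial segment of $S_U$ consisting of the points older than $p$. By \eqref{eq:offset}, every point of $S'$ has offset at least $2a$, where $a=cX^{-3\eta}$ for a small constant $c>0$. Take $C=C_2+1$ in the definition of $\kappa$. Whenever $|x-\pi_up|<a$, no term of $F_{S'}(u,x)$ is negative, and so
\[F^*_{S_U}(u,x)\ge F_{S'}(u,x)\gtrsim X^{1-10\eta}.\]

For fixed $u$ and $B$, a point $x$ lies in the discs $|x-\pi_up|<a$ of $O(X^{2+\eta})$ buried edges, by \eqref{eq:stack}. Integrating over these discs, we find that the number of buried edges in $B$ is
\[
O\Bigl(\frac{X^{2+\eta}}{a^2X^{2-20\eta}}\sum_{U\subset3B}\int_{u^\perp}(F^*_{S_U})^2\,dx\Bigr).
\]
Take expectations, apply Lemma~\ref{lem:proj} with $|S_U|\le D^3$, and sum over $B$. The expected number of buried edges is $O(X^{33\eta}\log^2X)$ times the number of roots of side $\sigma$.

Each such edge has scale $\sigma/X$. Summing over $\delta$ with $X$ fixed, and using Lemma~\ref{lem:roots}, gives cost $O(X^{33\eta-1}\Lambda\log^2X)$. Since $33\eta<1$, the sum over the powers of two $X$ is $O(\Lambda)$. \qed

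\section{Lower bounds}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Le and Solomon~\cite{LS} proved the following for $\eps=\Omega(n^{-1/(d-1)})$: there are $n$ points in $\reals^d$ on which every $(1+\eps)$-spanner has $\Omega(\eps^{1-d}n)$ edges and lightness $\Omega(\eps^{-d})$. We obtain the other terms from a planar sequence. It adds short perpendicular teeth to a repeated subdivision of a segment, the device behind the one-dimensional bound of~\cite{BT}.

Put $m=\lfloor K/3\rfloor\ge1$ and $m'=\min\{m,1/\eps\}$. Start with $(0,0)$ and $(1,0)$, and run $m$ phases. At the start of a phase, the $x$-coordinates of the existing points divide $[0,1]$ into gaps. For each gap $(a,a+g)$, put $x_0=a+g/4$ and $h=g/(4m)$, and proceed as follows.
\begin{enumerate}
\item Insert the \emph{tooth}, which consists of the points $(x_0,i\eps h)$ for the integers $0\le i\le1/\eps$.
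\item Insert $p_j=(x_0+t_j,0)$ for $j=0,1,\dots$, where $t_j=(g/2)(1-8\eps)^j$, as long as $t_j\ge g/(4m')$.
\end{enumerate}
Each gap receives at most $\eps^{-2}$ points, so at most $\eps^{-3m}\le n$ points are used. At the end, pad the sequence to $n$ points on the base segment. The teeth of one phase have total length at most $1/(4m)$. Hence $L\le5/4$.

Consider the moment when $p=p_j$ arrives, and put $t=t_j\ge h$. For a point $q$ of its tooth, $|pq|\le\sqrt2\,t$. The spanner must contain a path from $p$ to $q$ whose first edge $pz$ satisfies
\[|pz|+|zq|-|pq|\le\sqrt2\,\eps t.\]
A point $z$ outside the open gap has $|pz|+|zq|\ge2t$, so it is excluded. An earlier point $p_i$ has $|pp_i|\ge8\eps t$ and $|p_iq|\ge|pq|$, so it is excluded too. Thus $z$ lies on the tooth. There the left side is at least $(1-1/\sqrt2)|zq|$, and so $|zq|\le5\eps t$.

One edge from $p$ therefore serves at most $11t/h$ of the at least $1/\eps$ tooth points. So the edges from $p$ to the tooth weigh at least $\max\{t,h/(11\eps)\}$. The gap has $\Omega(\eps^{-1}\log2m')$ points $p_j$, and $\sum_jt_j=\Omega(g/\eps)$. It thus forces weight
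\[\Omega\Bigl(\frac g\eps+\frac{g\log2m'}{m\eps^2}\Bigr).\]
The gaps of each phase have total length $1$. Summing over the phases gives $\Omega(m/\eps+\eps^{-2}\log2m')$, as required. The sequence is fixed in advance, so the bound also holds for randomized algorithms that always maintain a spanner.
\end{proof}

\section{Conclusion and future work}

In dimension at least three, an arbitrary order of checks costs only the additive term $\eps^{-1}\log n/\log(1/\eps)$ in lightness, and this term is already forced on a line. In the plane, the order can also force a factor $\log(1/\eps)$ in the leading term. The exact planar lightness for $\log n=\eps^{-o(1)}$ remains open. It would also be interesting to know whether the same bounds can be reached by a rule that, like the one in~\cite{GZ}, consults only the edges already built.

\begin{thebibliography}{10}
\small
\bibitem{BCF} S.~Bhore, J.~Conroy, and A.~Filtser. Dynamic light spanners in doubling metrics. arXiv:2603.23490, 2026.
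\bibitem{BFKT} S.~Bhore, A.~Filtser, H.~Khodabandeh, and C.~D. T\'oth. Online spanners in metric spaces. arXiv:2202.09991, 2022.
\bibitem{BT} S.~Bhore and C.~D. T\'oth. Online Euclidean spanners. arXiv:2107.00684, 2021.
\bibitem{DS} G.~David and S.~Semmes. Singular integrals and rectifiable sets in $\reals^n$. \emph{Ast\'erisque}, 193, 1991.
\bibitem{GZ} J.~Gao and D.~Zhou. The emergence of sparse spanners and greedy well-separated pair decomposition. arXiv:0905.2605, 2009.
\bibitem{GSW} L.~Guth, N.~Solomon, and H.~Wang. Incidence estimates for well spaced tubes. \emph{Geom. Funct. Anal.}, 29:1844--1863, 2019.
\bibitem{Jones} P.~W. Jones. Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.}, 102:1--15, 1990.
\bibitem{LS} H.~Le and S.~Solomon. Truly optimal Euclidean spanners. In \emph{Proc. FOCS}, 2019. arXiv:1904.12042.
\bibitem{Oki} K.~Okikiolu. Characterization of subsets of rectifiable curves in $\reals^n$. \emph{J. London Math. Soc.}, 46:336--348, 1992.
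\bibitem{Smid} M.~Smid. The weak gap property in metric spaces of bounded doubling dimension. In \emph{Efficient Algorithms}, LNCS 5760, 2009.
\end{thebibliography}
\end{document}
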